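\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\Zn}{\mathbb{Z}/n\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\arr}{\rightarrow(k\text{-AP})_r}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title[A polynomial window for van der Waerden's theorem]{A Polynomial Threshold Window for van der Waerden's Theorem in Random Subsets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fix $k\ge3$ and $r\ge2$ and consider the property that every $r$-colouring of a set contains a monochromatic $k$-term arithmetic progression. We prove that this property has a sharp threshold in random subsets of $\{1,\dots,n\}$. Previously, sharpness was known only in $\Zn$, by work of Friedgut, H\`an, Person and Schacht for $r=2$ and of Friedgut, Kuperwasser, Samotij and Schacht for all $r$. In both settings we show, moreover, that the transition takes place in a window of relative width $n^{-\gamma}$ for some $\gamma=\gamma(k,r)>0$. This is best possible apart from the value of $\gamma$.

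The proof needs no symmetry and avoids the sharp threshold criteria of Friedgut and Bourgain. It combines the Efron--Stein inequality, a switching argument for pivotal elements, and hypergraph containers.
\end{abstract}

\maketitle

\section{Introduction}

Many Ramsey-type theorems remain true in sparse random subsets of their ground set, and the density at which this starts to happen is usually known up to a constant factor. Much less is known about how quickly the transition occurs. We study this question for van der Waerden's theorem.

A \emph{$k$-AP} in $[n]=\{1,\dots,n\}$ or in $\Zn$ is a set of $k$ distinct elements of the form $a,a+d,\dots,a+(k-1)d$. We write $A\arr$ if every $r$-colouring of $A$ contains a monochromatic $k$-AP. For a finite set $V$, the random set $V_p$ contains each element of $V$ independently with probability $p$. The order of the threshold was found by R\"odl and Ruci\'nski~\cite{RR95,RR97}.

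\begin{theorem}[R\"odl \& Ruci\'nski]\label{thm:RR}
For $k\ge3$ and $r\ge2$ there are $c_1>c_0>0$ such that $\PP([n]_p\arr)$ tends to $0$ if $p\le c_0n^{-1/(k-1)}$ and to $1$ if $p\ge c_1n^{-1/(k-1)}$.
\end{theorem}

Friedgut, H\`an, Person and Schacht~\cite{FHPS} proved that in $\Zn$ the threshold for two colours is sharp. Friedgut, Kuperwasser, Samotij and Schacht~\cite{FKSS} extended this to any number of colours.

\begin{theorem}[\cite{FHPS,FKSS}]\label{thm:FKSS}
For $k\ge3$ and $r\ge2$ there is a function $c(n)$, bounded between two positive constants, such that for every fixed $\eps>0$ the probability $\PP((\Zn)_p\arr)$ tends to $0$ if $p\le(1-\eps)c(n)n^{-1/(k-1)}$ and to $1$ if $p\ge(1+\eps)c(n)n^{-1/(k-1)}$.
\end{theorem}

Both proofs start from the criterion of Friedgut and Bourgain~\cite{Fri99}. As their authors point out, they need a transitive group of symmetries, so they do not apply to $[n]$, the original setting of Theorem~\ref{thm:RR}. Theorem~\ref{thm:FKSS} also gives no rate at which $\eps$ may tend to zero. Our main result covers $[n]$ and gives a polynomial rate in both settings.

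\begin{theorem}\label{thm:main}
For all $k\ge3$ and $r\ge2$ there are $\gamma>0$ and $c_1>c_0>0$ with the following property. Let $V=[n]$ or $V=\Zn$. There is a function $c(n)\in[c_0,c_1]$ such that for all sufficiently large $n$
\[
\PP\big(V_p\arr\big)\
\begin{cases}
\le n^{-\gamma}, &\text{if } p\le(1-n^{-\gamma})\,c(n)\,n^{-\frac1{k-1}},\\[2pt]
\ge 1-n^{-\gamma}, &\text{if } p\ge(1+n^{-\gamma})\,c(n)\,n^{-\frac1{k-1}}.
\end{cases}
\]
\end{theorem}

The proof also works for every subset $V$ of $[n]$ or $\Zn$ whose density is bounded away from zero (see the end of Section~\ref{sec:main}).

Both polynomial bounds in Theorem~\ref{thm:main} are of the right form. The derivative of $\PP(V_p\arr)$ with respect to $p$ is the covariance of this event with $|V_p|$, divided by $p(1-p)$. By the Cauchy--Schwarz inequality it is $O(\sqrt{n/p})$ for $p\le1/2$, so the window has relative width $\Omega(n^{-(k-2)/(2k-2)})$. Moreover, $\PP(V_p\arr)\ge p^{W}$, where $W$ is the van der Waerden number for $k$ and $r$. We do not determine the best exponent $\gamma$, and we do not show that $c(n)$ converges. The analogous convergence problem for graphs is open as well (see~\cite[Problem~2.4]{Conlon}).

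Polynomial windows were recently obtained for random $k$-SAT by Carenini~\cite{Car} and then by OpenAI~\cite{OAI} (see also~\cite{Gam}), and for $2$-colourability of random hypergraphs by Zakharov~\cite{Zak}. From~\cite{OAI} we take our first step, which is to apply the Efron--Stein inequality to a capped hitting time. The later steps in~\cite{OAI,Zak} use that the constraints are independent and uniformly distributed, which fails for the progressions in a random set. We use the container theorem~\cite{BMS,ST} together with a second round of exposure as in~\cite{FHPS}, and we handle more than two colours with lists as in~\cite{FKSS}. The main new ingredient is a switching argument which shows that a typical pivotal element lies in two progressions consisting entirely of pivotal elements.

\section{Pivotal elements and the hitting time}\label{sec:piv}

From now on we fix $k\ge3$, $r\ge2$ and a real number $b\ge1$, and we set
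\[
\rho=n^{-1/(k-1)}\qquad\text{and}\qquad p=b\rho,\qquad\text{so that}\qquad np^{k-1}=b^{k-1}.
\]
Let $V$ be an arbitrary subset of $[n]$ or of $\Zn$. We always assume that $n$ is sufficiently large. Constants, including implicit ones, may depend on $k$, $r$, $b$ and on the parameter $\delta$ where there is one, but never on $V$. A set $Z\subseteq V$ is \emph{Ramsey} if $Z\arr$, and an $r$-colouring is \emph{proper} if it has no monochromatic $k$-AP.

Let $U=(U_v)_{v\in V}$ be independent and uniform on $[0,1]$. For $0\le t\le b$ put $R_t=\{v\colon U_v\le t\rho\}$, which is distributed as $V_{t\rho}$, and put $R=R_b$. For $A\subseteq V$ let
\[
T_A=\min\big(\{t\in[0,b]\colon R_t\setminus A\text{ is Ramsey}\}\cup\{b\}\big),
\]
and write $T=T_\emptyset$ and $T_z=T_{\{z\}}$. We shall deduce Theorem~\ref{thm:main} from the following bound.

\begin{theorem}\label{thm:var}
There is $\gamma=\gamma(k,r,b)>0$ such that $\Var T\le n^{-\gamma}$.
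\end{theorem}

For $0\le t<b$ the set of \emph{pivotal} elements at time $t$ is
\[
P_t=\{z\colon R_t\text{ is Ramsey and }R_t\setminus\{z\}\text{ is not}\}=\{z\colon T\le t<T_z\}.
\]
Thus $z$ is pivotal during a time interval of length $X_z=T_z-T$.

\begin{fact}\label{fact:basic}
The following hold.
\begin{enumerate}[label=\upshape(\alph*)]
\item $\Var T\le\sum_{z}\EE X_z^2$.
\item $\sum_z\EE X_z\le b$.
\item $\PP(|P_t|>K\text{ and }T\le t-\eps)\le\exp(-\eps K/b)$ for all $t<b$ and $\eps,K>0$.
\end{enumerate}
\end{fact}

\begin{proof}
Since $T_z$ does not depend on $U_z$, part (a) is the Efron--Stein inequality~\cite[Theorem~3.1]{BLM}. Let $\theta(t)$ be the probability that $R_t$ is Ramsey. The Margulis--Russo formula gives $\EE|P_t|=t\theta'(t)$, so $\sum_z\EE X_z=\int_0^bt\theta'(t)\,dt\le b$. For (c) we may assume $\eps\le t$. Condition on $R_t$, which determines $P_t$. Every Ramsey subset of $R_t$ contains $P_t$, and $P_t\subseteq R_{t-\eps}$ has conditional probability $(1-\eps/t)^{|P_t|}$.
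\end{proof}

\section{Lemmas and the proof of the main theorem}

\subsection{Outline of the proof}
Call an element $z$ of a set $P$ \emph{tight in $P$} if $P$ contains two $k$-APs whose intersection is $\{z\}$, and \emph{loose in $P$} otherwise. We bound $\sum_z\EE X_z^2$ by estimating the number of loose elements of $P_t$ in two ways.

By Fact~\ref{fact:basic}(c), the set $P_t$ is small except during a short period after $T$. Small subsets of $R$ are almost forests, so a fixed proportion of their elements are loose.

On the other hand, elements that stay pivotal for long are rarely loose. Given $z\in P_t$, delete elements of the progressions through $z$ for as long as the set remains Ramsey. Afterwards $z$ lies in two progressions that meet only in $z$ and consist of pivotal elements. Undoing the deletion essentially amounts to adding a bounded number of random progressions through $z$. If $z$ was loose, this addition destroys the pivotality of some element $y$. The container theorem shows that if this is likely, then $y$ would have ceased to be pivotal very soon anyway. That can happen only for a set of times $t$ of small measure.

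\subsection{Lemmas}
We refer to the $k$-APs contained in $V$ as \emph{edges}. Every element lies in at most $kn$ edges and every two elements lie in at most $k^3$ edges. The \emph{link} of $z\in V$ is
\[
L(z)=\{e\setminus\{z\}\colon e\text{ is an edge containing }z\}.
\]
So $|L(z)|\le kn$, and each element of $V$ lies in at most $k^3$ members of $L(z)$. A \emph{connection} is a triple $(u,f,y)$ such that $|f|=k-2$ and $f\cup\{u,y\}$ is an edge. We set
\[
D=\frac{\log n}{\sqrt{\log\log n}},\qquad \kappa=\frac1{20k^2},\qquad K=n^\kappa,
\]
and we let $C_0$ be a sufficiently large constant. A set $Z\subseteq V$ is \emph{tame} if $|Z|\le2pn$ and for all $u,v,z\in V$, not necessarily distinct,
\begin{enumerate}[label=(Z\arabic*)]
\item\label{Z1} at most $D$ members of $L(z)$ are contained in $Z$;
\item\label{Z2} at most $C_0/p$ connections $(u,f,y)$ satisfy $f\subseteq Z$;
\item\label{Z3} for at most $D$ members $g\in L(z)$ there are connections $(u,f,y)$ and $(v,f',y')$ with $y,y'\in g$, $f\ne f'$ and $f\cup f'\subseteq Z$.
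\end{enumerate}
We call $Z$ \emph{good} if $Z\cup G$ is tame for every $G\subseteq V$ with $|G|\le\log\log n$. Both properties are inherited by subsets.

\begin{lemma}\label{lem:good}
The set $R$ is good with probability $1-n^{-\omega(1)}$.
\end{lemma}

The next lemma provides the lower bound on the number of loose elements.

\begin{lemma}\label{lem:loose}
There is $\eta>0$ such that, with probability at least $1-K^{-2}$, every $P\subseteq R$ with $|P|\le K$ has at least $\eta|P|$ loose elements.
\end{lemma}

These two lemmas are proved in Section~\ref{sec:local}. The third lemma says that if many members of one link make a set Ramsey, then so does a very sparse random set. Its proof is in Section~\ref{sec:sprinkle}.

\begin{lemma}\label{lem:sprinkle}
For every $\delta>0$ there is $\gamma>0$ such that the following holds. Let $x,z\in V$ and let $Z$ be a tame set such that $Z\cup g$ is Ramsey for at least $\delta n$ members $g\in L(z)$. If $q\ge n^{-\gamma}\rho$, then $Z\cup(V\setminus\{x\})_q$ is Ramsey with probability at least $1-\exp(-n^{1/4})$.
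\end{lemma}

Let $Y_z$ be the measure of the set of times $t\in[0,b)$ at which $z$ is a loose element of $P_t$. In Section~\ref{sec:switch} we derive the following upper bound from Lemmas~\ref{lem:good} and~\ref{lem:sprinkle}.

\begin{lemma}\label{lem:switch}
For every $\delta>0$ there is $\gamma>0$ such that $\sum_z\EE Y_z^2\le\delta\sum_z\EE X_z^2+n^{-\gamma}$.
\end{lemma}

\subsection{Proof of the main theorem}\label{sec:main}

\begin{proof}[Proof of Theorem~\ref{thm:var}]
Let $\eta$ be given by Lemma~\ref{lem:loose}, and let $\gamma'$ be given by Lemma~\ref{lem:switch} for $\delta=\eta^2/8$. Put $\eps=K^{-1/2}$ and $S=\sum_z\EE X_z^2$. We have
\[
\sum_zX_z^2=2\int_T^b|P_t|\,(t-T)\,dt,
\]
and we split the range of integration into three parts.

The times $t<T+\eps$ contribute at most $2\eps\sum_zX_z$, which has expectation at most $2b\eps$ by Fact~\ref{fact:basic}(b). By Fact~\ref{fact:basic}(c), the times $t\ge T+\eps$ with $|P_t|>K$ contribute at most $2b^2n\exp(-\sqrt K/b)$ in expectation.

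At all other times $|P_t|\le K$. If the conclusion of Lemma~\ref{lem:loose} fails, which has probability at most $K^{-2}$, these times contribute at most $2b^2K$. If it holds, they contribute at most
\[
\frac2\eta\sum_z\int_T^b\one[z\text{ is loose in }P_t]\,(t-T)\,dt
\le\frac2\eta\sum_zX_zY_z
\le\frac12\sum_zX_z^2+\frac2{\eta^2}\sum_zY_z^2.
\]
Taking expectations and applying Lemma~\ref{lem:switch}, we obtain
\[
S\le\frac S2+\frac S4+O\big(K^{-1/2}+n^{-\gamma'}\big).
\]
Since $S$ is finite, $S=O(n^{-\kappa/2}+n^{-\gamma'})$, and Fact~\ref{fact:basic}(a) completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Theorems~\ref{thm:RR} and~\ref{thm:FKSS} there are constants $0<a<1<a'$ such that, with probability tending to $1$, the set $V_{a\rho}$ is not Ramsey and $V_{a'\rho}$ is Ramsey. Take $b=2a'$ and $c(n)=\EE T$. Then $a/2\le c(n)\le3a'/2$ for large $n$. By Theorem~\ref{thm:var} we can choose $\gamma>0$ with $\Var T\le n^{-4\gamma}$, and Chebyshev's inequality gives
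\[
\PP\big(|T-c(n)|\ge n^{-\gamma}c(n)\big)\le4a^{-2}n^{-2\gamma}\le n^{-\gamma}.
\]
For $t<b$ the set $R_t$ is Ramsey exactly when $T\le t$. We apply this with $t=(1\pm n^{-\gamma})c(n)$ and use monotonicity.
\end{proof}

The same deduction applies to any subset $V$ of $[n]$ or $\Zn$ with $|V|\ge\alpha n$, with constants that also depend on $\alpha>0$. Indeed, $a$ exists by monotonicity. For $a'$ we use the random Szemer\'edi theorem~\cite{CG,Sch}: if $a'$ is large, then with probability tending to $1$ every subset of $[n]_{a'\rho}$ of relative density at least $\alpha/(2r)$ contains a $k$-AP.

\section{Proofs of Lemmas~\ref{lem:good} and~\ref{lem:loose}}\label{sec:local}

We begin with an observation on edges that share two elements. Call $u$ and $v$ \emph{close} if $a(u-v)=0$ for some integer $1\le a\le k^2$. In $[n]$ this just means $u=v$. In $\Zn$ every element is close to $O(1)$ elements.

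\begin{fact}\label{fact:two}
Let the edges $e$ and $f$ share two distinct elements $y$ and $y'$, and let $u\in e\setminus\{y\}$ and $v\in f$. Then $u$ and $v$ are close, or $\alpha(y-u)=\beta(u-v)$ for some integers with $0<|\alpha|\le2k^2$ and $|\beta|\le k^2$.
\end{fact}

\begin{proof}
Let $d$ and $d'$ be common differences of $e$ and $f$. Write $y-u=id$, $y'-u=i'd$, $y-v=jd'$ and $y'-v=j'd'$, where the coefficients are differences of positions in the progressions. Then $i'(y-u)=i(y'-u)$ and $j'(y-v)=j(y'-v)$. Eliminating $y'$ gives
\[
(i'j-ij')(y-u)=i(j'-j)(u-v).
\]
We have $0<|i(j'-j)|\le k^2$. So $u$ and $v$ are close if $i'j=ij'$, and otherwise the second alternative holds.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:good}]
By Chernoff's inequality, $|R|\le3pn/2$ with probability $1-n^{-\omega(1)}$. Fix $u$, $v$, $z$ and put $M=2k^{11}$. Each quantity in \ref{Z1}--\ref{Z3} is at most the number of members of a certain indexed family that are contained in $Z$. These families consist of the sets $g\in L(z)$ for~\ref{Z1}, of the sets $f$ indexed by $(f,y)$ for~\ref{Z2}, and of the sets $f\cup f'$ indexed by $(g,y,y',f,f')$ for~\ref{Z3}.

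Each family has at most $Mn$ members, and every $x\in V$ lies in at most $M$ of them. For instance, if $x\in f$ in the third family, then $x$ and $u$ leave at most $k^4$ choices for $(f,y)$. After that there are at most $k^3$ choices for $g$, at most $k$ for $y'$ and at most $k^3$ for $f'$. All members have between $s$ and $2k$ elements, where $s=k-1$ for \ref{Z1} and \ref{Z3}, and $s=k-2$ for \ref{Z2}.

Split the family greedily into at most $2kM$ classes of pairwise disjoint sets. The probability that $R$ contains at least $h$ members of a given class is at most $(\mathrm eMnp^s/h)^h$. For $s=k-1$ we take $h=D/(4kM)$, so that $h\log h=\omega(\log n)$. For $s=k-2$ we take $h=\mathrm e^2Mb^{k-1}/p$. In both cases the probability is $n^{-\omega(1)}$. Adding a set $G$ with $|G|\le\log\log n$ to $R$ raises each count by at most $M\log\log n\le D/2$. The lemma follows from a union bound over the classes and over $u$, $v$ and $z$.
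\end{proof}

Like the proof of the $0$-statement in~\cite{RR97}, the next proof rests on a first moment estimate for small configurations.

\begin{proof}[Proof of Lemma~\ref{lem:loose}]
It suffices to consider sets $P$ that are connected by the edges they contain, since an element is loose in $P$ exactly when it is loose in its component.

Say that $y$ is \emph{determined} by a set $Q$ if $ay=a_1q_1+a_2q_2+a_3q_3$ for some $q_1,q_2,q_3\in Q$ and some integers $a\ne0$, $a_1$, $a_2$, $a_3$ of absolute value at most $k^3$. A set $Q$ determines $O(|Q|^3)$ elements. We call $Q\subseteq P$ \emph{closed} if it determines no element of $P\setminus Q$. Two elements of an edge determine all the others. Hence
\begin{equation}\label{eq:closed}
\text{if $Q$ is closed, then every edge $e\subseteq P$ with $e\not\subseteq Q$ satisfies $|e\cap Q|\le1$.}
\end{equation}

\smallskip\noindent\emph{Exploring $P$.}
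We start with a set $Q$ consisting of one element of $P$ and enlarge it until $Q=P$. If $Q$ is not closed, we add one element of $P\setminus Q$ determined by $Q$. This is a \emph{special step}. If $Q$ is closed, we take the earliest added $v\in Q$ that lies in an edge $e\subseteq P$ with $e\not\subseteq Q$, and we add the other $k-1$ elements of $e$, following a fixed order of $V$. This is a \emph{regular step} with \emph{root} $v$. A \emph{round} consists of a regular step and all special steps that directly follow it. We write $m=|P|$ and denote the number of special steps by $w$.

Fix $m\le K$ and $w$. There are at most $n$ choices for the first element and $2^m$ for the sequence of step types. The positions of the roots form a non-decreasing sequence, so there are at most $4^m$ choices for them. Each regular step then has at most $kn$ outcomes and each special step has $O(K^3)$. Note that $K^3\le p^{-1/(2k)}$ and $np=b^{k-1}p^{2-k}$. So for some constant $C>1$ the expected number of such explorations inside $R$ is at most
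\[
C^m\,p^{2-k}\,p^{(1-\frac1{2k})w}.
\]
Choose a constant $\zeta>0$ with $C^{\zeta\log n}\le p^{-1/4}$ and put $x=\lfloor m/(\zeta\log n)\rfloor$. If $w\ge k-1+x$, the bound above is at most $C^mp^{(1+x)/2}\le p^{1/4}$. Hence, with probability at least $1-K^2p^{1/4}$, every exploration of a connected set $P\subseteq R$ with $m\le K$ satisfies
\begin{equation}\label{eq:w}
w\le k-2+\Big\lfloor\frac{m}{\zeta\log n}\Big\rfloor.
\end{equation}

Call two edges with exactly one common element \emph{aligned} if they have common differences $d_1$ and $d_2$ with $ad_1=a'd_2$ for some integers with $0<|a|\le2k^2$ and $|a'|\le2k^2$. There are $O(n^2)$ aligned pairs, so $R$ contains one with probability $O(n^2p^{2k-1})=O(p)$.

From now on we assume that \eqref{eq:w} holds, that $R$ contains no aligned pair, and that $R$ satisfies~\ref{Z1}. This fails with probability at most $K^2p^{1/4}+O(p)\le K^{-2}$.

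\smallskip\noindent\emph{If $m<\zeta\log n$, then $P$ has a loose element.}
Here $w\le k-2$. If there is no regular step, then $m\le k-1$ and all elements are loose. Otherwise let $B$ be the set added in the last round. Then $Q=P\setminus B$ is closed and $|B|\le2k-3$.

Suppose that every $y\in B$ lies in two edges of $P$ that meet only in $y$. By~\eqref{eq:closed}, each of these two edges has at least $k-1$ elements in $B$. It follows that $|B|=2k-3$, that each of them has exactly $k-1$ elements in $B$, and that together they cover $B$.

If $k=3$, then $B=\{y_1,y_2,y_3\}$ and there are edges $\{y_i,y_{i+1},v_i\}$ with $v_i\in Q$, where indices are taken modulo $3$. Thus $\alpha_i(y_{i+1}-v_i)=\beta_i(y_i-v_i)$ with $(\alpha_i,\beta_i)\in\{(1,-1),(1,2),(2,1)\}$. Eliminating $y_2$ and $y_3$ yields
\[
(\alpha_1\alpha_2\alpha_3-\beta_1\beta_2\beta_3)y_1
=\beta_2\beta_3(\alpha_1-\beta_1)v_1+\alpha_1\beta_3(\alpha_2-\beta_2)v_2+\alpha_1\alpha_2(\alpha_3-\beta_3)v_3.
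\]
No product of three numbers from $\{-1,2,1/2\}$ equals $1$, so the coefficient of $y_1$ is a non-zero integer. Hence $Q$ determines $y_1$, a contradiction.

If $k\ge4$, let $y_1\in B$, let $e_1$ and $e_2$ be its two edges, and let $y_2\in(e_1\cap B)\setminus\{y_1\}$. The two edges of $y_2$ cover the $k-1\ge3$ elements of $e_2\cap B$. So one of them, say $e_3$, shares two elements $u$ and $u'$ with $e_2$. Let $d_i$ be a common difference of $e_i$. Then
\[
u-u'=ad_3=a'd_2\qquad\text{and}\qquad ld_1=y_2-y_1=(y_2-u)+(u-y_1)=id_3+jd_2,
\]
where all coefficients have absolute value less than $k$ and $a,l\ne0$. Hence $al\,d_1=(ia'+ja)d_2$. So $e_1$ and $e_2$ are aligned, again a contradiction.

\smallskip\noindent\emph{The set $P$ has at least $m/3-m_0$ loose elements, for some constant $m_0\ge1$.}
Call a round \emph{plain} if it has no special step, and call its $k-1$ elements plain too. At most $1+kw$ elements are not plain.

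No two distinct plain elements $y$ and $y'$ are close. Indeed, if they were close and came from different rounds, then the later one would be determined at the start of its round. If they came from one edge with root $v$ and difference $d$, then $ad=0$ for some $1\le a\le k^3$. Then $ay=av$, so $v$ would determine $y$.

Consider a round that adds a set $B$ to the closed set $Q$. We charge to this round all edges contained in $Q\cup B$ but not in $Q$. By~\eqref{eq:closed}, such an edge has at most one element in $Q$, which we call its \emph{foot}. If the round is plain, then all these edges contain $B$, and $|B|\ge2$. This has two consequences. First, the two edges witnessing that a plain element is tight cannot both be charged to its own round, so every tight plain element is a foot. Second, by Fact~\ref{fact:two} and because $Q$ is closed, the feet of the edges charged to one plain round are pairwise close. So at most one of them is plain.

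The other rounds add at most $kw$ elements in total, and every edge charged to one of them contains at least two of these elements. So there are at most $E=\min\{k^5w^2,kDw\}$ such edges. If $s$ is the number of plain rounds, then $(k-1)s\ge m-1-kw$, and the number of loose elements is at least
\[
(k-1)s-s-E\ge\tfrac12(m-1-kw)-E.
\]
By~\eqref{eq:w} we have $w\le k+o(m)$. Moreover, $w^2\le2k^2+o(m)$ if $m\le(\log n)^{3/2}$, and $Dw=O(Dm/\log n)=o(m)$ otherwise. Here $o(m)/m$ tends to zero as $n\to\infty$, uniformly in $m$. This proves the assertion.

\smallskip
The lemma follows with $\eta=1/(6m_0)$, from the first assertion if $m<6m_0$ and from the second otherwise.
\end{proof}

\section{Proof of Lemma~\ref{lem:sprinkle}}\label{sec:sprinkle}

We use the container theorem of Balogh, Morris and Samotij in the following form. Here $\Delta_i(H)$ is the largest number of hyperedges of $H$ that contain a given set of $i$ vertices.

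\begin{theorem}[Container theorem]\label{thm:BMS}
For all $\ell\in\mathbb N$, $c\ge1$ and $\xi\in(0,1)$ there is $c'$ such that the following holds. Let $H$ be a non-empty $\ell$-uniform hypergraph and let $\tau\in(0,1)$ satisfy $\Delta_i(H)\le c\tau^{i-1}e(H)/v(H)$ for all $i\in[\ell]$. Then there are at most $\sum_{i\le c'\tau v(H)}\binom{v(H)}i$ vertex sets, called containers, such that each spans at most $(\xi+c'\tau)e(H)$ hyperedges and every independent set lies in one of them.
\end{theorem}

This is \cite[Theorem~2.2]{BMS} applied to the family of sets that span at least $\xi e(H)$ hyperedges, all of which have at least $\xi v(H)/c$ vertices. The containers are the sets $S\cup f(S)$ of that theorem, and the term $c'\tau$ accounts for the at most $|S|\Delta_1(H)$ hyperedges that meet $S$.

\begin{proof}[Proof of Lemma~\ref{lem:sprinkle}]
We may assume that $Z$ is not Ramsey. A \emph{trace} of $y\in V$ is a member of $L(y)$ contained in $Z$. The traces of $g\in L(z)$ are the traces of its elements, and $N(g)$ denotes their union. A colouring \emph{blocks} the colour $i$ at $y$ if it gives colour $i$ to all elements of some trace of $y$. By~\ref{Z2},
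\begin{equation}\label{eq:deg}
\text{every $u\in Z$ lies in $N(g)$ for at most $k^3C_0/p$ members $g\in L(z)$.}
\end{equation}

\smallskip\noindent\emph{Cleaning.}
Put $\ell_0=\lceil8k^3C_0/\delta\rceil$. Among the members $g\in L(z)$ for which $Z\cup g$ is Ramsey, we keep those that satisfy the following conditions:
\begin{enumerate}[label=(\roman*)]
\item $g\cap Z=\emptyset$;
\item no edge $e\subseteq Z\cup g$ satisfies $2\le|e\cap g|\le k-2$;
\item any two traces of $g$ are equal or disjoint;
\item $|N(g)|\le\ell_0$.
\end{enumerate}
Condition (i) fails for at most $k^3|Z|$ members. Suppose that (i) holds and that the edge $e$ violates~(ii). Then $e$ has at least two elements in $Z$. If one of them, say $u$, is not close to $z$, then Fact~\ref{fact:two} for the edges $e$ and $g\cup\{z\}$ leaves $O(1)$ choices for $g$ once $u$ is given. Otherwise $e$ contains two elements close to $z$, which leaves $O(1)$ choices for $e$ and hence for $g$. So (ii) excludes $O(|Z|)$ further members. By~\ref{Z3} with $u=v$, condition (iii) fails for at most $D|Z|$ members. Finally, \eqref{eq:deg} gives $\sum_g|N(g)|\le2k^3C_0n$, so (iv) fails for at most $\delta n/4$ members. As $D|Z|=o(n)$, we keep at least $\delta n/2$ members.

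Every member $g$ that we keep has the following property:
\begin{equation}\label{eq:block}
\text{every proper colouring of $Z$ blocks at least $r-1$ colours at some $y\in g$.}
\end{equation}
Otherwise each of the $k-1\ge2$ elements of $g$ has two unblocked colours, and we can give them unblocked colours that are not all equal. By (i) and (ii) this yields a proper colouring of $Z\cup g$, which is impossible.

In particular, $g$ has a trace, so two elements of $N(g)$ lie in an edge that meets $g$. By (iv), each set therefore occurs as $N(g)$ for only $O(1)$ of the members we kept. We can thus select a family $\cG$ of $\Omega(n)$ of them for which the sets $N(g)$ are distinct and have a common size $\ell$, where $2\le\ell\le\ell_0$.

\smallskip\noindent\emph{Containers.}
We identify a colouring $\psi$ with the set of pairs $(u,\psi(u))$. Let $H$ be the $\ell$-uniform hypergraph on $Z\times[r]$ whose hyperedges are the colourings $\psi\colon N(g)\to[r]$, with $g\in\cG$, that block at most $r-2$ colours at each $y\in g$. By~\eqref{eq:block}, every proper colouring of $Z$ is an independent set of $H$. By (iii), each $N(g)$ can be coloured so that no trace of $g$ is monochromatic. Hence $|\cG|\le e(H)\le r^\ell|\cG|$ and $e(H)/v(H)=\Omega(1/p)$.

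From~\eqref{eq:deg} we get $\Delta_1(H)=O(1/p)$. Two distinct elements $u,v\in Z$ lie in a common trace of $g$ for $O(1)$ members $g$. By~\ref{Z3}, they lie in disjoint traces of $g$ for at most $D$ members. Hence $\Delta_2(H)=O(D)$. Put $\tau=p^{1/\ell_0}$. For $2\le i\le\ell$ we have $\tau^{i-1}/p\ge1/\tau\ge D$, so Theorem~\ref{thm:BMS} applies with a constant $c$. With $\xi=r^{-\ell}/4$ it gives $\exp(O(\tau pn\log n))$ containers, each spanning at most $|\cG|/2$ hyperedges.

Let $C$ be a container that contains a proper colouring of $Z$. Then all the lists $C(u)=\{i\colon(u,i)\in C\}$ with $u\in Z$ are non-empty. Call a trace \emph{frozen to $i$} if all its elements have the list $\{i\}$. For at least half of the members $g\in\cG$, no hyperedge arising from $g$ lies in $C$. For such a member $g$, condition (iii) lets us colour $N(g)$ from the lists so that only the frozen traces of $g$ are monochromatic. This colouring is not a hyperedge, so some $y\in g$ has traces frozen to $r-1$ different colours.

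Each $y$ lies in at most $k^3$ members of $\cG$. Hence there are a colour $i_C$ and a set $F_C\subseteq V\setminus(Z\cup\{x\})$ of size $\Omega(n)$ such that every $y\in F_C$ has a trace frozen to each colour other than $i_C$.

\smallskip\noindent\emph{The random set.}
Put $\gamma=1/(2k(k-1)\ell_0)$. By monotonicity we may assume that $q=n^{-\gamma}\rho$. Let $W=(V\setminus\{x\})_q$ and suppose that $Z\cup W$ has a proper colouring. Its restriction to $Z$ lies in some container $C$, and then all elements of $W\cap F_C$ have colour $i_C$. So $W\cap F_C$ contains no edge.

By Szemer\'edi's theorem and the averaging argument of Varnavides~\cite{Sz,Var}, a set of size $\Omega(n)$ in $[n]$ or $\Zn$ contains $\Omega(n^2)$ $k$-APs. So for fixed $C$ the expected number of edges in $W\cap F_C$ is $\mu=\Omega(n^2q^k)=\Omega(\sqrt\tau\,pn)$. The sum of $q^{|e\cup e'|}$ over all ordered pairs of intersecting, possibly equal, edges in $F_C$ is
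\[
\overline\Delta\le\mu\,(1+k^2nq^{k-1}+k^5q)=O(\mu).
\]
By Janson's inequality~\cite[Chapter~2]{JLR}, the set $W\cap F_C$ contains no edge with probability at most $\exp(-\mu^2/(2\overline\Delta))=\exp(-\Omega(\mu))$. Consequently, $Z\cup W$ fails to be Ramsey with probability at most
\[
\exp\big(O(\tau pn\log n)-\Omega(\sqrt\tau\,pn)\big)\le\exp(-n^{1/4}),
\]
where we used $\sqrt\tau\log n=o(1)$ and $\sqrt\tau\,pn\ge p^{5/4}n\ge n^{3/8}$.
\end{proof}

\section{Proof of Lemma~\ref{lem:switch}}\label{sec:switch}

Two standard devices appear in this proof. We compare pivotality events through local modifications, as in the work of Aizenman and Grimmett~\cite{AG} on percolation. We also replace planted constraints by random ones one at a time, as in~\cite{Fri99}.

\begin{proof}[Proof of Lemma~\ref{lem:switch}]
Put $\pi=p/(1-p)$ and $\lambda=2kb^{k-1}$, so that $kn\pi^{k-1}\le\lambda$. Choose an integer $J\ge1$ with $\sum_{j>J}\lambda^j/j!\le\delta/3$, and put $\delta'=\delta/(6\lambda\mathrm e^\lambda)$. Let $\gamma'$ be given by Lemma~\ref{lem:sprinkle} for $\delta'$. We may assume that $\gamma'\le\kappa/2$. Put $\eps=Jn^{-\gamma'}$.

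If $z\in P_t$, then $R_t\setminus\{z\}$ has a proper colouring, and this colouring does not extend to $z$. So $R_t$ contains a monochromatic member of $L(z)$ in each colour, and in particular two disjoint members. Select two disjoint members by a rule that depends only on $R_t$ and $z$, and let $B(R_t,z)$ be their union.

We call a set $A\subseteq V$ \emph{$(z,t)$-admissible} for the outcome $U$ if
\begin{enumerate}[label=(A\arabic*)]
\item\label{A1} $R$ is good, $z\in P_t$, $T+\eps\le t<b-\eps$ and $|A|\le kD$;
\item\label{A2} every element of $A$ lies in some $g\in L(z)$ with $g\subseteq A\cup P_t$;
\item\label{A3} for some $y\in B(R_t,z)$ the set $(R_t\setminus\{y\})\cup A$ is Ramsey, but $R_{t+\eps}\setminus\{y\}$ is not.
\end{enumerate}
Let $W_{z,t}$ be the sum of $\pi^{|A|}$ over all $(z,t)$-admissible sets $A$. We shall prove that
\begin{equation}\label{eq:first}
\tfrac12\,\EE Y_z^2\le\int_0^b\EE\big[W_{z,t}\,(T_z-t)\big]\,dt+2^{kD+1}\eps\,\EE X_z+n^{-\omega(1)}
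\end{equation}
and
\begin{equation}\label{eq:second}
\EE\big[W_{z,t}\,(T_z-t)\big]\le\delta\,\EE\big[\one[z\in P_t]\,(T_z-t)\big]+n^{-\omega(1)},
\end{equation}
uniformly in $z$ and $t$. Note that $\int_0^b\one[z\in P_t](T_z-t)\,dt=X_z^2/2$. So these estimates and Fact~\ref{fact:basic}(b) give
\[
\sum_z\EE Y_z^2\le\delta\sum_z\EE X_z^2+2^{kD+2}b\eps+n^{-\omega(1)}.
\]
Since $2^{kD}=n^{o(1)}$, the lemma then follows with $\gamma=\gamma'/2$.

\smallskip\noindent\emph{Proof of~\eqref{eq:first}.}
The times at which $z$ is loose in $P_t$ form a set of measure $Y_z$ to the left of $T_z$. Hence
\begin{equation}\label{eq:Y}
\tfrac12Y_z^2\le\int_0^b\one[z\text{ is loose in }P_t]\,(T_z-t)\,dt.
\end{equation}
By Lemma~\ref{lem:good}, the outcomes in which $R$ is not good contribute $n^{-\omega(1)}$ to the expectation of this integral. Suppose that $R$ is good, and let $N_t$ be the union of the members of $L(z)$ contained in $R_t$. Then $|N_b|\le kD$. Call a time $t$ \emph{exceptional} if $|t-T_A|\le\eps$ for some $A\subseteq N_b$. The exceptional times have measure at most $2^{kD+1}\eps$, and the integrand in~\eqref{eq:Y} is at most $X_z$. This accounts for the second term in~\eqref{eq:first}.

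Now let $t$ be a non-exceptional time at which $z$ is loose in $P_t$. Choose an inclusion-maximal set $A\subseteq N_t$ such that $R_t\setminus A$ is Ramsey. Let $U^A$ be the outcome obtained from $U$ by setting $U_v=1$ for all $v\in A$, and use primes for the objects that belong to $U^A$. Thus $R'_t=R_t\setminus A$, $T'=T_A$ and $T'_z\ge T_z$. We check that $A$ is $(z,t)$-admissible for $U^A$.

The set $R'\subseteq R$ is good, and $z\in P'_t$. Since $T_A\le t$ and $t$ is not exceptional, $T'+\eps\le t$. The maximality of $A$ gives $N_t\setminus A\subseteq P'_t$, which implies~\ref{A2}. As $z$ is loose in $P_t$, some element $y$ of $B(R'_t,z)\subseteq N_t\setminus A$ does not belong to $P_t$. So $(R'_t\setminus\{y\})\cup A=R_t\setminus\{y\}$ is Ramsey. On the other hand, $y\in P'_t$, so $T_{A\cup\{y\}}>t$. As $t$ is not exceptional, even $T_{A\cup\{y\}}>t+\eps$. Therefore $t+\eps<b$ and $R'_{t+\eps}\setminus\{y\}$ is not Ramsey. This establishes \ref{A1} and \ref{A3}.

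For a fixed set $A$ define
\[
F_A(U)=\one[A\text{ is $(z,t)$-admissible for }U]\,(T_z-t)\ge0.
\]
We have shown that, if $R$ is good and $t$ is not exceptional, then the integrand in~\eqref{eq:Y} is at most $\sum_A\one[A\subseteq R]\,F_A(U^A)$. The value $F_A(U^A)$ is independent of $(U_v)_{v\in A}$, and it equals $F_A(U)$ whenever $A\cap R=\emptyset$. Therefore
\[
\EE\big[\one[A\subseteq R]\,F_A(U^A)\big]=p^{|A|}\,\EE F_A(U^A)=\pi^{|A|}\,\EE\big[\one[A\cap R=\emptyset]\,F_A(U)\big]\le\pi^{|A|}\,\EE F_A(U).
\]
Summing over $A$ and integrating over $t$ yields~\eqref{eq:first}.

\smallskip\noindent\emph{Proof of~\eqref{eq:second}.}
By~\ref{A1} we may assume that $t<b-\eps$. For $0\le i\le J$ put $t_i=t+(J-i)n^{-\gamma'}$, so that $t_0=t+\eps$ and $t_J=t$. Let $\cS$ be the event that the following holds for all $y\in V$, all $i\in[J]$ and all $G\subseteq V$ with $|G|\le kJ$:
\begin{quote}
if $Z=(R_{t_i}\setminus\{y\})\cup G$ is tame and $Z\cup g$ is Ramsey for at least $\delta'n$ members $g\in L(z)$, then $(R_{t_{i-1}}\setminus\{y\})\cup G$ is Ramsey.
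\end{quote}
Given $R_{t_i}$, the other elements of $V$ belong to $R_{t_{i-1}}$ independently, each with probability at least $n^{-\gamma'}\rho$. By Lemma~\ref{lem:sprinkle} with $x=y$ and a union bound, $\cS$ fails with probability at most $n^{O(1)}\exp(-n^{1/4})$. By~\ref{A1} and Fact~\ref{fact:basic}(c), the probability that $W_{z,t}\ne0$ and $|P_t|>K$ is at most $\exp(-n^{\kappa/2}/b)$. We always have $W_{z,t}\le(n+1)^{kD}\le\exp(\log^2n)$, so these two events contribute $n^{-\omega(1)}$ to the left-hand side of~\eqref{eq:second}.

It remains to show that $W_{z,t}\le\delta$ whenever $R$ is good, $z\in P_t$, $|P_t|\le K$ and $\cS$ holds. For each admissible set $A$ choose a maximal family of pairwise disjoint members $g_1,\dots,g_j$ of $L(z)$ contained in $A$, where possibly $j=0$. Put $A_0=g_1\cup\dots\cup g_j$ and $A_1=A\setminus A_0$. For given $j$, the sum of $\pi^{|A_0|}$ over all possible sets $A_0$ is at most $\lambda^j/j!$. We distinguish three types of admissible sets.

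First consider those with $A_1\ne\emptyset$. By~\ref{A2} and the maximality of the family, every element of $A_1$ lies in a member of $L(z)$ that meets $A_0\cup P_t$. Given $A_0$, this confines $A_1$ to a set of at most $k^4(kj+K)$ elements. Since $\pi K=o(1)$, these sets contribute at most
\[
\sum_{j\ge0}\frac{\lambda^j}{j!}\Big((1+\pi)^{k^4(kj+K)}-1\Big)
=(1+\pi)^{k^4K}\exp\big(\lambda(1+\pi)^{k^5}\big)-\mathrm e^\lambda=o(1),
\]
which is less than $\delta/3$.

The sets with $A_1=\emptyset$ and $j>J$ contribute at most $\delta/3$, by the choice of $J$.

Finally, let $A=g_1\cup\dots\cup g_j$ with $j\le J$, and let $y$ be as in~\ref{A3}. For $0\le i\le j$ put
\[
Z_i=(R_{t_i}\setminus\{y\})\cup g_1\cup\dots\cup g_i.
\]
By~\ref{A3}, the set $Z_0$ is not Ramsey, while $Z_j$ is. So there is an index $i\in[j]$ such that $Z_{i-1}$ is not Ramsey and $Z_i$ is. We count the sequences $(g_1,\dots,g_j)$ for which this happens. There are at most $2k$ choices for $y\in B(R_t,z)$ and $j$ choices for $i$. Fix $g_1,\dots,g_{i-1}$ such that $Z_{i-1}$ is not Ramsey, and let $G$ be their union. Since $R$ is good, $(R_{t_i}\setminus\{y\})\cup G$ is tame. So $\cS$ leaves fewer than $\delta'n$ choices of $g_i$ that make $Z_i$ Ramsey. The number of sequences is therefore at most
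\[
2k\cdot j\cdot\delta'n\cdot(kn)^{j-1}=2j\delta'(kn)^j.
\]
All $j!$ orderings of the family chosen for $A$ are counted here. Hence the sets of the third type contribute at most
\[
\sum_{j=1}^J2j\delta'\,\frac{\lambda^j}{j!}\le2\delta'\lambda\mathrm e^\lambda=\frac\delta3.
\]
Altogether $W_{z,t}\le\delta$. This proves~\eqref{eq:second} and the lemma.
\end{proof}

\end{document}
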